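\documentclass[11pt]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Int}{int}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{Flag complexes embed in rational homology spheres in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $k$-dimensional flag complex is an induced subcomplex of a flag rational homology sphere of dimension $k+3$. Over $\F_2$, dimension $2k+1$ is needed in general. Thus the extremal complexes for the face numbers and Betti numbers of flag complexes all occur in flag rational homology spheres of codimension three. We deduce that in characteristic zero there is no range of degrees, growing with the dimension, in which homology spheres have the Lefschetz property: For every $d\geq 7$, some flag rational homology $(d-1)$-sphere has no Artinian reduction on which a linear form is injective in degree $3$. The proof is by rational surgery on manifolds with corners.
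\end{abstract}

\maketitle

\section{Introduction and Overview}\label{sec:Intro}
A simplicial complex is \textit{flag} if its faces are exactly the cliques of its underlying graph. The extremal theory of flag complexes is governed by the \textit{Tur\'an complexes} $\Delta(T_r(n))$, the clique complexes of the complete $r$-partite graphs on $n$ vertices with parts as equal as possible. They maximize the face numbers for a given dimension and number of vertices~\cite{Zykov}, and they underlie Frohmader's inequalities between consecutive face numbers~\cite{Frohmader}. Chong and Nevo~\cite{ChongNevo} showed that they are also extremal for homology over any field: A flag $(r-1)$-complex with top Betti number $a$ has $f$-polynomial coefficient-wise at least $(1+(\sqrt[r]{a}+1)x)^r$, with equality for $\Delta(T_r(rn))$.

Much of the interest in these questions comes from flag spheres; see \cite{AH,Gal}. Given a field $\Bbbk$, an $m$-dimensional complex $\Sigma$ is a \textit{$\Bbbk$-homology sphere} if the link of each face $F$, including $F=\emptyset$, has the homology over $\Bbbk$ of the sphere $S^{m-|F|}$. It is natural to ask which flag complexes can occur inside such a $\Sigma$. In characteristic $2$ the restrictions are severe. The theorem of van Kampen and Flores~\cite{vanKampen,Flores} keeps $\Delta(T_{k+1}(3k+3))$ out of $S^{2k}$, and every $k$-dimensional subcomplex $\Delta$ of a $2k$-dimensional $\F_2$-homology sphere satisfies the Gr\"unbaum--Kalai--Sarkaria inequality
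\begin{equation}\label{eqn:GKS}
f_k(\Delta)\leq (k+2)f_{k-1}(\Delta),
\end{equation}
where $f_i$ counts $i$-dimensional faces; see \cite{Adiprasito,PP}. Our main result is that over $\Q$, there is no restriction at all from codimension three onward.

\begin{theorem}\label{thm:Main}
Let $\Delta$ be a $k$-dimensional simplicial complex, and let $m\geq k+3$. Then $\Delta$ is an induced subcomplex of an $m$-dimensional $\Q$-homology sphere $\Sigma$. If $\Delta$ is flag, then $\Sigma$ can be chosen to be flag.
\end{theorem}

Since $\Sigma$ has finitely many links, it is also a homology sphere over every field of sufficiently large characteristic. Codimension one is impossible for $k\geq 1$, because $\Delta(T_{k+1}(3k+3))$ has the non-planar graph $K_{3,3}$ as a link, while $2$-dimensional homology spheres are spheres. The closest earlier result is due to Avramidi~\cite{Avramidi}, who used rational homotopy theory and rational surgery to construct a $(k+3)$-manifold that is rationally equivalent to a product of $k$ punctured tori; see also \cite[Thm. F]{AOS}. We use the same two tools, whose combination goes back to Sullivan~\cite{Sullivan}. The difference is that we prescribe a subcomplex rather than a homotopy type, which requires compatible surgeries in the links of all its faces.

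Applied to Tur\'an complexes, Theorem \ref{thm:Main} shows that lying in a flag rational homology sphere of codimension three does not improve the bounds of Zykov or of Chong--Nevo, and that \eqref{eqn:GKS} fails over $\Q$ by an unbounded factor for every $k\geq 3$.

Our main application concerns face rings. Let $\Sigma$ be a $(d-1)$-dimensional $\Bbbk$-homology sphere, let $\Theta$ be a linear system of parameters of its face ring $\Bbbk[\Sigma]$, and let $A=\Bbbk[\Sigma]/(\Theta)$. The algebraic form of the $g$-conjecture asks for $\Theta$ and a linear form $\ell$ such that $\ell\colon A_i\to A_{i+1}$ is injective for all $i<d/2$. In characteristic $2$, Papadakis and Petrotou~\cite{PP} proved this by showing that the generic $A$ is \textit{anisotropic}, i.e. $u^2\neq 0$ for all non-zero $u$ of degree at most $d/2$. In characteristic $p$, Karu, Larson and Stapledon~\cite{KLS} obtained injectivity in degrees up to about $d/p$. For $\Q$-homology spheres, injectivity in degree $1$ follows from rigidity theory~\cite{Kalai,Lee}, and anisotropy was left open in \cite{KX}. We show that both properties fail from degree $3$ onward, however large $d$ is.

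\begin{theorem}\label{thm:Lefschetz}
For every $d\geq 7$, there is a flag $(d-1)$-complex $\Sigma$ with the following properties. If $\Bbbk$ is a field of characteristic zero or of sufficiently large characteristic, then $\Sigma$ is a $\Bbbk$-homology sphere, and for every linear system of parameters $\Theta$, the algebra $A=\Bbbk[\Sigma]/(\Theta)$ satisfies:
\begin{enumerate}
\item[(i)] For every $\ell\in A_1$ and every $3\leq i\leq d-4$, the map $\ell\colon A_i\to A_{i+1}$ is neither injective nor surjective.
\item[(ii)] There is a non-zero $u\in A_3$ such that $u^2=0$.
\end{enumerate}
\end{theorem}

The Lefschetz property was announced for all rational homology spheres in \cite{Adiprasito}, and for homology spheres over any infinite field in \cite{APP}. Theorem \ref{thm:Lefschetz} shows that these statements do not hold in that generality. It does not affect their validity for $\F_2$-homology spheres in characteristics $0$ and $2$, a class that includes all triangulated spheres.

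A second application concerns the approach of Davis and Okun~\cite{DO} to the Charney--Davis conjecture. For a flag complex $L$, let $b_i^{(2)}(L)$ be the $i$-th $\ell^2$-Betti number of the associated right-angled Coxeter group. When $L$ is a sphere, the Singer conjecture predicts that $b_i^{(2)}(L)=0$ unless $2i=\dim L+1$. For rational homology spheres we get the following right-angled counterpart of Avramidi's examples.

\begin{corollary}\label{cor:Singer}
For every $r\geq 4$, there is a flag $\Q$-homology sphere $L$ of dimension at most $r+2$ such that $b_r^{(2)}(L)\neq 0$.
\end{corollary}

\textbf{Outline:}
Section \ref{sec:Preliminaries} fixes notation and states the results from topology that we use. In Section \ref{sec:Fillings}, we prove that a framed manifold lies in the boundary of a rationally acyclic manifold, provided that its own boundary has a suitable map to a wedge of rational $2$-spheres. Such wedges can be chosen functorially, and in Section \ref{sec:Spheres} this lets us apply the result to all links at once, thereby proving Theorem \ref{thm:Main}. Theorem \ref{thm:Lefschetz} and Corollary \ref{cor:Singer} are proven in Section \ref{sec:Applications}. Section \ref{sec:FurtherRemarks} lists open problems.

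\section{Preliminaries}\label{sec:Preliminaries}
Write $[n]:=\{1,\dots,n\}$. Homology has coefficients in $\Q$ unless stated otherwise. A space is \textit{acyclic} if it is non-empty and its reduced homology vanishes.

\subsection{Simplicial complexes}
All simplicial complexes are finite. The link of a face $\sigma$ of $K$ is denoted by $\Lk_K(\sigma)$. For oriented faces $\rho\subset\sigma$ with $|\sigma|=|\rho|+1$, the incidence number is denoted by $[\sigma:\rho]$. Being a homology sphere is a topological property, so it is preserved under subdivision~\cite[Sec. II.5]{Stanley}.

\begin{lemma}\label{lem:FlagSubdivision}
If $\Delta$ is a subcomplex of $\Sigma$, then $\Sigma$ has a subdivision $\Sigma'$ that contains $\Delta$ as an induced subcomplex, and that is flag whenever $\Delta$ is flag.
\end{lemma}

\begin{proof}
Star every face $\tau\in\Sigma\setminus\Delta$ at a new vertex $\hat\tau$, in order of decreasing dimension. The faces of the resulting complex $\Sigma'$ are the sets $\rho\cup\{\hat\tau_1,\dots,\hat\tau_j\}$ with $j\geq 0$, $\rho\in\Delta$ and $\rho\subsetneq\tau_1\subsetneq\dots\subsetneq\tau_j$. Hence $\Delta$ is induced. In a clique of $\Sigma'$, the new vertices form a chain, while the old vertices form a clique of $\Delta$ contained in every member of this chain. If $\Delta$ is flag, then this clique of $\Sigma'$ is a face.
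\end{proof}

\begin{lemma}\label{lem:Filtration}
Let $Z\subseteq X$ be simplicial complexes, where $Z$ may have no faces at all. To each $\eta\in X\setminus Z$, assign a finite set $\mu(\eta)$ disjoint from the vertex set of $X$, such that $\mu(\eta)\subseteq\mu(\eta')$ whenever $\eta'\subseteq\eta$. Then the relative chain complex with basis $\{\alpha\cup\eta:\eta\in X\setminus Z,\ \alpha\subseteq\mu(\eta)\}$ has the same homology as the relative chain complex with basis $\{\eta\in X\setminus Z:\mu(\eta)=\emptyset\}$.
\end{lemma}

\begin{proof}
The basis elements with $\mu(\eta)\neq\emptyset$ span a subcomplex of the first complex, and the quotient is the second complex. Filter this subcomplex by $|\eta|$. Each graded piece is a direct sum of shifted augmented chain complexes of non-empty simplices, so the subcomplex has zero homology.
\end{proof}

\subsection{Wedges of rational $2$-spheres}
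For a finite-dimensional $\Q$-vector space $U$, let $\mathbb{L}(U)$ be the free graded Lie algebra on $U$ in degree $1$, with zero differential. Its spatial realization $B(U)$ is a simply connected CW complex, homotopy equivalent to a wedge of rationalized $2$-spheres; see \cite{Quillen} and \cite[Secs. 17, 22--24]{FHT}. We use the following properties.
\begin{enumerate}
\item[(B1)] $U\mapsto B(U)$ is a functor to topological spaces, and not merely to the homotopy category.
\item[(B2)] $\widetilde{H}_i(B(U);\Z)=0$ for $i\neq 2$, and $\pi_2(B(U))=H_2(B(U);\Z)=U$, naturally in $U$.
\item[(B3)] $\pi_3(B(U))$ is a $\Q$-vector space spanned by the Whitehead products $[u,u']$ for $u,u'\in U$.
\end{enumerate}

\subsection{Framed manifolds and surgery}
A \textit{framed} manifold is a compact smooth manifold with a trivialization of its stable normal bundle; in particular it is oriented. The reduced framed bordism groups of $B(U)$ are its stable homotopy groups, which by (B2) and Serre's theorem equal its reduced homology groups. Thus:
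\begin{enumerate}
\item[(B4)] If $P$ is a closed framed manifold with $\dim P\neq 2$ that is a framed boundary, then every map $P\to B(U)$ extends over some framed manifold with boundary $P$.
\end{enumerate}

\begin{theorem}[{see \cite[Thms. 1.1, 1.2, 5.2]{Wall}}]\label{thm:Surgery}
Let $W$ be a framed $e$-manifold with $e\geq 5$, and let $\phi\colon W\to B$ be a map to a simply connected CW complex. By framed surgeries over $B$ in the interior of $W$, we can make $W$ connected and simply connected. Assume this has been done, and let $\alpha\in\pi_{i+1}(B,W)$ have boundary $x\in H_i(W)$, where $2\leq i\leq e/2$. If $2i=e$, then assume that $x\cdot x=0$. Then we can perform a framed surgery over $B$ on an embedded $S^i\times D^{e-i}\subset\Int W$ that represents $2\alpha$.
\end{theorem}

Here, ``over $B$'' means that $\phi$ extends over the trace of the surgery. The factor $2$ matters only when $2i=e$ and $i$ is odd, where it makes the $\Z/2$-valued self-intersection invariant vanish.

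\subsection{Manifolds with corners}\label{subsec:Corners}
Fix $n$ and a sufficiently large $N$. Let $Q:=[0,\infty)^{n+1}\times\R^N$, and denote the first $n+1$ coordinates by $x_0,\dots,x_n$. For $\sigma\subseteq[n]$, let $Q_\sigma$ be the face of $Q$ on which $x_v=0$ for all $v\in\sigma$. Orient $Q_\sigma$ by contracting the volume form of $Q$ with the vectors $-\partial/\partial x_v$ for $v\in\sigma$, taken in order. Then $Q_{\sigma\cup\{v\}}$ appears in the boundary of $Q_\sigma$ with the sign $[\sigma\cup\{v\}:\sigma]$.

A \textit{block over $\sigma$} is a compact smooth submanifold with corners $V\subset Q_\sigma$, together with a framing of its normal bundle, such that near each face of $Q_\sigma$, both $V$ and the framing are products in the coordinates that vanish on this face. These are the neatly embedded framed manifolds with faces of \cite{Janich,Laures}. For $\tau\supseteq\sigma$, the intersection $V\cap Q_\tau$ is a (possibly empty) block over $\tau$. The next lemma is the usual rounding and introduction of corners.

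\begin{lemma}\label{lem:Corners}
Let $\sigma\subsetneq[n]$. Suppose that for each $\tau\supsetneq\sigma$ we are given a block $V_\tau$ over $\tau$, either empty or of dimension $e+1-|\tau\setminus\sigma|$, such that $V_\tau\cap Q_{\tau'}=V_{\tau'}$ as blocks whenever $\tau\subseteq\tau'$. Let $Y:=\bigcup_{\tau\supsetneq\sigma}V_\tau$.
\begin{enumerate}
\item[(i)] After rounding corners, $Y$ is a framed $e$-manifold with boundary $Y\cap\{x_0=0\}$.
\item[(ii)] Suppose that $V$ is a framed $(e+1)$-manifold whose boundary contains $Y$ as a framed submanifold. Then there is a block $V_\sigma$ over $\sigma$ with $V_\sigma\cap Q_\tau=V_\tau$ for all $\tau\supsetneq\sigma$, and a homeomorphism $V_\sigma\to V$ that is the identity on $Y$ and takes $V_\sigma\cap\{x_0=0\}$ onto the closure of $\partial V\setminus Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product structures extend $Y$ to a framed collar in a neighborhood of $\bigcup_{\tau\supsetneq\sigma}Q_\tau$ in $Q_\sigma$. Push the boundary of the orthant $[0,\infty)^{[n]\setminus\sigma}$ slightly inward, to a smooth hypersurface that bounds a half-space. The collar meets the corresponding hypersurface of $Q_\sigma$ in a smooth framed copy of $Y$, which gives (i). Since $N$ is large, $V$ embeds with a normal framing on the inner side of this hypersurface, extending the framed embedding of the copy of $Y$, and with the rest of $\partial V$ in $\{x_0=0\}$. Its union with the collar is the required block.
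\end{proof}

\section{Acyclic fillings of framed manifolds}\label{sec:Fillings}
Throughout this section, let $B=B(U)$, let $Y$ be a framed $e$-manifold, and let $\phi\colon\partial Y\to B$ be a map. A \textit{filling} of $(Y,\phi)$ consists of an acyclic framed $(e+1)$-manifold $V$ whose boundary contains $Y$ as a framed submanifold, together with an extension of $\phi$ to the closure $W$ of $\partial V\setminus Y$. For $e\geq 4$, we say that $(Y,\phi)$ is \textit{admissible} if $\widetilde{H}_i(Y)=0$ for all $i\neq e-3$, and the composition
\begin{equation}\label{eqn:Admissible}
H_3(Y,\partial Y)\overset{\partial}{\longrightarrow}H_2(\partial Y)\overset{\phi_*}{\longrightarrow}H_2(B)=U
\end{equation}
is an isomorphism.

\begin{lemma}\label{lem:Dim3}
If $Y$ is a disjoint union of $3$-balls and $\phi_*[\partial Y]=0$, then $(Y,\phi)$ has a filling with $V=D^4$.
\end{lemma}

\begin{proof}
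Embed the balls disjointly in $\partial D^4$, preserving orientations; the framings then agree up to homotopy. The complement $W$ is a $3$-sphere with holes. Since $B$ is simply connected, the only obstruction to extending $\phi$ over $W$ is the sum in $\pi_2(B)=U$ of the classes of the boundary spheres, which is zero.
\end{proof}

\begin{lemma}\label{lem:Dim4}
If $Y$ is a boundary connected sum of $g$ copies of $S^1\times D^3$, and $(Y,\phi)$ is admissible, then $(Y,\phi)$ has a filling.
\end{lemma}

\begin{proof}
Attach $2$-handles to $Y\times[0,1]$ along the $g$ core circles in $Y\times\{1\}$. Since $\pi_1(SO(3))\to\pi_1(SO)$ is an isomorphism, we can attach them so that the framing extends. The resulting manifold $V$ is contractible and contains $Y=Y\times\{0\}$ in its boundary. The complement $W$ is a boundary connected sum of $g$ copies of $D^2\times S^2$. The spheres $b_j=\{\mathrm{pt}\}\times S^2\subset\partial W$ bound the cocores of the $1$-handles of $Y$, so by admissibility, $\phi_*b_1,\dots,\phi_*b_g$ form a basis of $U$.

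The manifold $W$ is obtained from $\partial W$ by attaching the $g$ discs $D^2\times\{\mathrm{pt}\}$ and one $4$-cell. Extend $\phi$ over the discs arbitrarily, and let $o\in\pi_3(B)$ be the obstruction to extending it over the $4$-cell. If we alter the extension on the $j$-th disc by $u_j\in\pi_2(B)$ for each $j$, then $o$ changes by $\sum_j\pm[u_j,\phi_*b_j]$. Indeed, the difference is the obstruction to mapping the double $\#_g(S^2\times S^2)$ of $W$ to $B$, so that the two spheres of the $j$-th summand go to $u_j$ and $\phi_*b_j$. By (B3), every element of $\pi_3(B)$ is such a sum, so we can arrange that $o=0$.
\end{proof}

\begin{theorem}\label{thm:Filling}
If $e\geq 5$ and $(Y,\phi)$ is admissible, then $(Y,\phi)$ has a filling.
\end{theorem}

\begin{proof}
Note that $Y$ is connected and has non-empty boundary. By (B4), $\phi$ extends over a framed manifold $W$ with the same boundary as $Y$. By Theorem \ref{thm:Surgery}, we may assume that $W$ is connected and simply connected. Then $M:=Y\cup W$ is a closed connected framed $e$-manifold. We shall first turn $M$ into a rational homology sphere by surgeries over $B$ in the interior of $W$.

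By excision and Lefschetz duality, $H_j(M,W)\cong H_j(Y,\partial Y)\cong H^{e-j}(Y)$, which vanishes unless $j\in\{3,e\}$. By \eqref{eqn:Admissible}, the connecting map $H_3(M,W)\to H_2(W)$ followed by $\phi_*$ is an isomorphism. Hence $\phi_*\colon H_*(W)\to H_*(B)$ is onto, the connecting map is injective, and its image is a complement of $\Ker\phi_*$ in $H_2(W)$. The exact sequence of $(M,W)$ thus yields isomorphisms
\begin{equation}\label{eqn:Kernel}
K_j:=\Ker\big(\phi_*\colon H_j(W)\to H_j(B)\big)\overset{\cong}{\longrightarrow}H_j(M)\qquad\text{for }0<j<e-1.
\end{equation}

Suppose that $M$ is not a rational homology sphere, and let $i$ be minimal such that $\widetilde{H}_i(M)\neq 0$. Then $i\leq e/2$ by Poincar\'e duality, and $i\geq 2$ by \eqref{eqn:Kernel}. Choose a non-zero $x\in H_i(M)$. If $2i=e$, then we can choose it so that $x\cdot x=0$. This is automatic for odd $i$. For even $i$, the framed manifold $M$ has signature zero by Hirzebruch's theorem, so its integral intersection form modulo torsion is unimodular and indefinite, and such a form represents zero~\cite[Chap. V, Thm. 3]{Serre}.

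By \eqref{eqn:Kernel} and the minimality of $i$, we have $H_j(B,W)=0$ for $j\leq i$, and $H_{i+1}(B,W)\cong K_i$. Since $W$ and $B$ are simply connected, the rational relative Hurewicz theorem gives $\pi_{i+1}(B,W)\otimes\Q\cong K_i$. So by Theorem \ref{thm:Surgery}, we can perform a framed surgery over $B$ on some $S^i\times D^{e-i}\subset\Int W$ whose core represents a non-zero multiple of $x$. As $i\geq 2$ and $e-i\geq 3$, the new $W$ is still connected and simply connected.

Let $M'$ be the new closed manifold, and let $M_0:=M\setminus(S^i\times\Int D^{e-i})$. The group $H_j(M,M_0)$ vanishes unless $j\in\{e-i,e\}$. Some class of $M$ has non-zero intersection number with $x$, so $H_{e-i}(M)\to H_{e-i}(M,M_0)\cong\Q$ is onto. Therefore $H_j(M_0)\to H_j(M)$ is injective for all $j\leq i$. On the other hand, $H_j(M',M_0)=0$ for $j\leq i$, so $H_j(M_0)\to H_j(M')$ is onto for all $j\leq i$. For $j=i$, this last map kills a parallel copy of the core, which is non-zero in $H_i(M_0)$ because it maps to a non-zero multiple of $x$. We conclude that $\widetilde{H}_j(M')=0$ for $j<i$, and that $\dim H_i(M')<\dim H_i(M)$. After finitely many such steps, $M$ is a rational homology sphere.

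Finally, choose an $e$-ball $D\subset\Int W$, and deform $\phi$ relative to $\partial W$ so that it is constant on $D$. Let
\[V:=(M\setminus\Int D)\times[0,1],\]
with corners rounded. This is an acyclic framed manifold whose boundary contains $Y=Y\times\{0\}$. The closure of $\partial V\setminus Y$ is the union of $(W\setminus\Int D)\times\{0\}$, on which $\phi$ is already defined, and a remaining part attached along $\partial D\times\{0\}$. Extend $\phi$ over the remaining part as a constant map.
\end{proof}

\section{Homology spheres containing a given complex}\label{sec:Spheres}
Throughout this section, fix $k\geq 0$ and $n\geq k+2$, and let $K$ be the complex of all subsets of $[n]$ of size at most $k+1$. For $\sigma\in K$, the link $\Lk_K(\sigma)$ is the $(k-|\sigma|)$-skeleton of a simplex, so its reduced homology is concentrated in degree $k-|\sigma|$.

Let $U_\sigma$ be the $\Q$-vector space generated by symbols $[F]$ for the facets $F\supseteq\sigma$ of $K$, subject to the relations
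\begin{equation}\label{eqn:Relations}
\sum_{F\supset\rho}[F:\rho]\,[F]=0\qquad\text{for all }\rho\in K\text{ with }\rho\supseteq\sigma\text{ and }|\rho|=k.
\end{equation}
Thus $U_\sigma\cong\widetilde{H}^{k-|\sigma|}(\Lk_K(\sigma))$. For $\sigma\subseteq\tau$, the rule $[F]\mapsto[F]$ defines a linear map $U_\tau\to U_\sigma$. By (B1), we get maps $\iota_{\tau,\sigma}\colon B(U_\tau)\to B(U_\sigma)$ that commute strictly.

\begin{proposition}\label{prop:Blocks}
For every $\sigma\in K$, there is a block $V_\sigma$ over $\sigma$ of dimension $k+4-|\sigma|$, and a map $\phi_\sigma$ from $W_\sigma:=V_\sigma\cap\{x_0=0\}$ to $B(U_\sigma)$, such that:
\begin{enumerate}
\item[(i)] $V_\sigma$ is acyclic.
\item[(ii)] For $\sigma\subseteq\tau\subseteq[n]$, the block $V_\sigma\cap Q_\tau$ equals $V_\tau$ if $\tau\in K$, and is empty otherwise.
\item[(iii)] For faces $\sigma\subseteq\tau$, the restriction of $\phi_\sigma$ to $W_\tau$ equals $\iota_{\tau,\sigma}\circ\phi_\tau$.
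\end{enumerate}
\end{proposition}

\begin{proof}
We use descending induction on $|\sigma|$. For a facet $F$, let $V_F$ be a framed $3$-ball in $Q_F$ with boundary $W_F\subset\{x_0=0\}$, meeting no other proper face of $Q_F$. Let $\phi_F$ send the oriented sphere $W_F$ to the class $[F]\in\pi_2(B(U_F))$.

Now suppose that $|\sigma|\leq k$, and let $e:=k+3-|\sigma|$. By Lemma \ref{lem:Corners}(i),
\[Y_\sigma:=\bigcup_{\tau\in K,\ \tau\supsetneq\sigma}V_\tau\]
is a framed $e$-manifold with boundary $\bigcup_{\tau\supsetneq\sigma}W_\tau$. By (iii) and strict commutativity, the maps $\iota_{\tau,\sigma}\circ\phi_\tau$ glue to a map $\phi\colon\partial Y_\sigma\to B(U_\sigma)$. By Lemma \ref{lem:Corners}(ii), it suffices to find a filling of $(Y_\sigma,\phi)$.

If $e=3$, then $Y_\sigma$ is the disjoint union of the balls $V_F$ for $F\supset\sigma$, where $V_F$ appears with the sign $[F:\sigma]$. Hence $\phi_*[\partial Y_\sigma]=0$ by \eqref{eqn:Relations}, and Lemma \ref{lem:Dim3} gives a filling in which $V_\sigma$ is a $4$-ball.

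Next, let $e\geq 4$. We claim that $(Y_\sigma,\phi)$ is admissible. The sets $V_{\sigma\cup\{v\}}$ cover $Y_\sigma$. By (i) and (ii), the nerve of this cover is $\Lk_K(\sigma)$, and all non-empty intersections are acyclic. So by the homological nerve theorem, $Y_\sigma$ has the homology of $\Lk_K(\sigma)$, whose reduced homology is concentrated in degree $k-|\sigma|=e-3$. In particular,
\[\dim H_3(Y_\sigma,\partial Y_\sigma)=\dim H^{e-3}(Y_\sigma)=\dim U_\sigma.\]
For every facet $F\supset\sigma$, the ball $V_F\subset Y_\sigma$ has its boundary in $\partial Y_\sigma$, and \eqref{eqn:Admissible} sends its class to $[F]$. Thus \eqref{eqn:Admissible} is onto, and hence an isomorphism, as claimed.

If $e=4$, then $Y_\sigma$ is connected and orientable, and it is a union of $4$-balls glued in pairs along the disjoint $3$-balls $V_F$. It is therefore a boundary connected sum of copies of $S^1\times D^3$, and Lemma \ref{lem:Dim4} applies. If $e\geq 5$, then Theorem \ref{thm:Filling} applies.
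\end{proof}

Triangulate the compact manifold with corners $V_\emptyset$ so that every $V_\sigma$ and every $W_\sigma$ is a subcomplex, using a vertex set disjoint from $[n]$. We use the same symbols for these subcomplexes. Note that $W_\sigma$ is a manifold of dimension $k+3-|\sigma|$, and that
\[\partial W_\sigma=\bigcup_{\tau\supsetneq\sigma}W_\tau,\qquad\partial V_\sigma=W_\sigma\cup\bigcup_{\tau\supsetneq\sigma}V_\tau.\]
Since $W_\tau\subseteq W_\sigma$ and $V_\tau\subseteq V_\sigma$ whenever $\sigma\subseteq\tau$, the following are simplicial complexes:
\[\Sigma:=\{\sigma\cup\eta:\sigma\in K,\ \eta\in W_\sigma\}\ \subseteq\ \Xi:=\{\sigma\cup\eta:\sigma\in K,\ \eta\in V_\sigma\}.\]
Here $\eta$ may be the empty face, so $K\subseteq\Sigma$.

\begin{theorem}\label{thm:Sphere}
$\Sigma$ is a $\Q$-homology sphere of dimension $k+3$.
\end{theorem}

\begin{proof}
Let $m:=k+3$. Since $\dim W_\sigma=m-|\sigma|$, we have $\dim\Sigma=m$. For a non-empty face $\eta$ of $V_\emptyset$, let $\lambda(\eta):=\{v\in[n]:\eta\subset Q_{\{v\}}\}$. By Proposition \ref{prop:Blocks}(ii), $\lambda(\eta)$ is a face of $K$, and $\eta\in V_\sigma$ if and only if $\sigma\subseteq\lambda(\eta)$.

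First, consider a face $\sigma\cup\eta$ of $\Sigma$ with $\eta\neq\emptyset$. Its link consists of the sets $\alpha\cup\eta'$ with $\eta'\in\Lk_{W_\sigma}(\eta)$ and $\alpha\subseteq\lambda(\eta\cup\eta')\setminus\sigma$. The set $\lambda(\eta\cup\eta')\setminus\sigma$ is empty exactly when $\eta\cup\eta'\notin\partial W_\sigma$. So by Lemma \ref{lem:Filtration}, the reduced homology of this link is the reduced homology of $\Lk_{W_\sigma}(\eta)$ if $\eta\notin\partial W_\sigma$, and is the homology of the pair $(\Lk_{W_\sigma}(\eta),\Lk_{\partial W_\sigma}(\eta))$ otherwise. Since $W_\sigma$ is a manifold with boundary, in both cases we get $\Q$ in degree $m-|\sigma|-|\eta|$, and zero in all other degrees.

Next, consider a face $\sigma\in K$, possibly empty. We have
\[\Lk_\Xi(\sigma)=\{\alpha\cup\eta:\alpha\in\Lk_K(\sigma),\ \eta\in V_{\sigma\cup\alpha}\}.\]
Filter its augmented chain complex by $|\alpha|$. The graded pieces are direct sums of shifted augmented chain complexes of the acyclic complexes $V_{\sigma\cup\alpha}$, so $\Lk_\Xi(\sigma)$ is acyclic. The faces of $\Lk_\Xi(\sigma)$ that are not in $\Lk_\Sigma(\sigma)$ are the sets $\alpha\cup\eta$ with $\eta\in V_\sigma\setminus W_\sigma$ and $\alpha\subseteq\lambda(\eta)\setminus\sigma$. By Lemma \ref{lem:Filtration} and Lefschetz duality, it follows that
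\[\widetilde{H}_j(\Lk_\Sigma(\sigma))\cong H_{j+1}(\Lk_\Xi(\sigma),\Lk_\Sigma(\sigma))\cong H_{j+1}(V_\sigma,\partial V_\sigma)\cong H^{m-|\sigma|-j}(V_\sigma).\]
Since $V_\sigma$ is acyclic, this is $\Q$ for $j=m-|\sigma|$, and zero otherwise.
\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Theorem \ref{thm:Main}.}]
For sufficiently large $n$, the complex $\Delta$ is a subcomplex of $K$, and hence of the homology sphere in Theorem \ref{thm:Sphere}. Suspend this sphere $m-k-3$ times, and apply Lemma \ref{lem:FlagSubdivision}.
\end{proof}

\section{Lefschetz maps and $\ell^2$-Betti numbers}\label{sec:Applications}
The idea that a dense subcomplex obstructs the Lefschetz property is due to Kalai and Sarkaria; see \cite{Adiprasito} for an account.

\begin{proof}[\normalfont\textbf{Proof of Theorem \ref{thm:Lefschetz}.}]
Let $r:=d-3\geq 4$, choose an integer $t>(d+2)r^{r-1}$, and let $\Delta:=\Delta(T_r(rt))$. Since $\dim\Delta=d-4$, Theorem \ref{thm:Main} gives a flag $\Q$-homology sphere $\Sigma\supseteq\Delta$ of dimension $d-1$. Let $\Bbbk$ be any field whose characteristic is zero, or does not divide the order of the torsion in the integral homology of any link of $\Sigma$. Then $\Sigma$ is a $\Bbbk$-homology sphere, so $A$ is a Poincar\'e duality algebra with socle degree $d$; see \cite[Sec. II.5]{Stanley}.

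Let $\bar{A}:=\Bbbk[\Delta]/(\Theta)$, and let $J$ be the kernel of the surjection $A\to\bar{A}$. The complex $\Delta$ has $t^r$ facets and $rt$ vertices, so $\dim\Bbbk[\Delta]_r\geq t^r$ and $\dim\Bbbk[\Delta]_j\leq(rt)^{r-1}$ for all $j\leq r-1$. Consequently, for every linear form $\ell$,
\[\dim(\bar{A}/\ell\bar{A})_r\geq t^r-(d+1)(rt)^{r-1}>0.\]
Thus the standard graded algebra $A/\ell A$ is non-zero in every degree up to $r$, which means that $\ell\colon A_i\to A_{i+1}$ is not surjective for any $0\leq i\leq d-4$. This map is dual to $\ell\colon A_{d-1-i}\to A_{d-i}$, so $\ell$ is not injective in any of the degrees $3,\dots,d-1$. This proves (i).

For (ii), let $E\subseteq A_3$ be the orthogonal complement of $J_r$ under the perfect pairing $A_3\times A_r\to A_d$. Then
\[\dim E=\dim\bar{A}_r\geq t^r-d(rt)^{r-1}>(rt)^{r-1}\geq\dim\bar{A}_3.\]
Hence there is a non-zero $u\in E\cap J_3$. We have $u^2A_{d-6}\subseteq uJ_r=0$, so $u^2=0$ by Poincar\'e duality.
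\end{proof}

The next proof uses the vertex removal argument of Davis and Okun~\cite{DO}, as well as their Mayer--Vietoris and K\"unneth formulas.

\begin{proof}[\normalfont\textbf{Proof of Corollary \ref{cor:Singer}.}]
Suppose instead that $b_r^{(2)}$ vanishes on all flag $\Q$-homology spheres of dimension at most $r+2$. We claim that it then vanishes on all their induced subcomplexes. We use induction on the dimension of the sphere $\Sigma$, and then on the number of deleted vertices. If $v$ is a vertex of an induced subcomplex $L$ of $\Sigma$, then the Mayer--Vietoris sequence gives
\[b_r^{(2)}(L-v)\leq b_r^{(2)}(L)+b_r^{(2)}(\Lk_L(v)).\]
Since $\Sigma$ is flag, $\Lk_L(v)$ is an induced subcomplex of the flag homology sphere $\Lk_\Sigma(v)$. Both terms on the right vanish by induction, which proves the claim.

Now $\Delta:=\Delta(T_r(3r))$ is the join of $r$ copies of three isolated points, each of which has $b_1^{(2)}=1/2$ and no other $\ell^2$-homology. So $b_r^{(2)}(\Delta)=2^{-r}$. By Theorem \ref{thm:Main}, $\Delta$ is an induced subcomplex of a flag $\Q$-homology sphere of dimension $r+2$, a contradiction.
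\end{proof}

\section{Concluding Remarks}\label{sec:FurtherRemarks}
Theorem \ref{thm:Main} leaves only codimension two undecided. Likewise, in characteristic zero, the only degree in which injectivity might still hold for all homology spheres, beyond what rigidity theory gives, is degree $2$. Our method does not reach this case, since the $2$-spheres in $B(U)$ would become circles, and the surgery would no longer be simply connected.

\begin{problem}
Is every $k$-dimensional complex a subcomplex of a $(k+2)$-dimensional $\Q$-homology sphere? Is the generic map $\ell\colon A_2\to A_3$ injective for every $\Q$-homology sphere of dimension at least $4$?
\end{problem}

We have no control over the number of faces of $\Sigma$ outside $\Delta$. In particular, we do not obtain a counterexample to any inequality on the face numbers of the spheres themselves. Theorem \ref{thm:Lefschetz} and Corollary \ref{cor:Singer} do show that for rational homology spheres, the following questions cannot be answered by proving the Lefschetz property or the vanishing of $\ell^2$-homology.

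\begin{problem}
Is the $f$-vector of every $\Q$-homology sphere the $f$-vector of the boundary of a simplicial polytope? Does Gal's conjecture~\cite{Gal} on the non-negativity of the $\gamma$-vector hold for flag $\Q$-homology spheres?
\end{problem}

Finally, our proof does not say which primes have to be excluded in Theorem \ref{thm:Lefschetz}. By \cite{KLS}, these include all primes up to about $d/3$.

\begin{problem}
Given a prime $p$ and an integer $k$, what is the least $m$ such that every $k$-dimensional complex is a subcomplex of an $m$-dimensional $\F_p$-homology sphere?
\end{problem}

\end{document}
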